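# On the Quasiconformal Geometry of Postcritically Finite Julia Sets

Claude

*Autonomous unpublished manuscript*

*We use Hubbard Trees to show that no postcritically finite polynomial has a quasiconformally rigid Julia set, and to classify the Julia sets of well mixed trees up to quasiconformal maps of the plane.*

## Julia Sets up to Quasiconformal Maps.

Let $f$ be a polynomial of degree $d\ge2$, with filled Julia set $K$ and Julia set $J$. We assume that $f$ is *postcritically finite* (PCF), that is, every critical orbit is finite. Two Julia sets are *quasiconformally equivalent* if a quasiconformal homeomorphism of $\mathbf C$ carries one onto the other. We write $QC(J)$ for the group of homeomorphisms of $J$ which extend to quasiconformal homeomorphisms of $\mathbf C$. We ask how large this group is, and how much of $f$ is remembered by the equivalence class of $J$.

For PCF rational maps whose Julia sets are Sierpiński carpets, Bonk, Lyubich and Merenkov [BLM] proved that every quasisymmetry is a Möbius map, and that there are only finitely many. By contrast, Lyubich and Merenkov [LM] found Thompson's group among the quasisymmetries of the basilica. Belk and Forrest [BF] showed that the group is infinite for connected hyperbolic unicritical Julia sets, and that it contains Thompson's group $F$ under a condition on the ends of the Hubbard Tree. Whether it is infinite for every connected hyperbolic polynomial Julia set was left open. We settle this, and hyperbolicity turns out to be unnecessary.

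**Theorem A.** *For every PCF polynomial, and for every hyperbolic polynomial with connected Julia set, $QC(J)$ contains Thompson's group $F$.*

On the second question, Bonk and Meyer [BM] showed that all uniformly branching trivalent quasiconformal trees are quasisymmetrically equivalent (see [CIV] for higher valence). Their maps are between metric spaces, and need not extend to the plane. Equivalences of the whole plane were found by Luo, Mj and Mukherjee [LMM] for basilicas, where Fatou components touch. We treat the opposite situation, which includes dendrites and the airplane.

Our starting point is Poirier's classification [P] of PCF polynomials by expanding trees with angles. There, the angle between two edges at a Julia vertex with $m$ branches is normalized to be a multiple of $1/m$. We will see that these angles are what survives of $f$ in the quasiconformal class of $J$.

**Definition.** The *branches* at $x\in J$ are the components of $K-\{x\}$, and their number is the *valence* of $x$. A *node* is either a point of valence at least three or the closure of a bounded Fatou component. A regulated arc (see I.1.2) *passes through* a node if it meets the node and neither end of the arc lies in it.

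Suppose an oriented arc passes through a point node of valence $m$, and leaves by the $k$-th branch counterclockwise from the one by which it entered. Then the node has *type* $(m,k)$ on this arc; Poirier's angle is $k/m$. A Fatou node has *type* $\circ$.

We call $f$ *well mixed* if its Hubbard Tree has an edge, and there is a non-empty set $\Theta=\Theta(f)$ of types such that:

- (W1) distinct nodes are disjoint;
- (W2) for every oriented edge of the Hubbard Tree, the set of types of the nodes it passes through is $\Theta$;
- (W3) if some point has valence $m\ge3$, then $(m,k)\in\Theta$ for some $k$, and if there is a bounded Fatou component, then $\circ\in\Theta$.

**Theorem B.** *For well mixed polynomials $f$ and $g$, of any degrees, the following are equivalent.*

1. *$J(f)$ and $J(g)$ are quasiconformally equivalent.*
2. *Some homeomorphism of $\mathbf C$ carries $J(f)$ onto $J(g)$.*
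3. *$\Theta(f)=\Theta(g)$.*

*Moreover, every orientation preserving homeomorphism as in (2) is, on $J(f)$, a uniform limit of quasiconformal ones.*

**Theorem C.** *The sets $\Theta(f)$ are exactly the non-empty finite sets of types which are closed under $(m,k)\mapsto(m,m-k)$.*

**Corollary D.** *Within each of the following lists, all Julia sets are quasiconformally equivalent.*

1. *The real polynomials $z^2+c$, $c\ne-2$, for which $0$ is strictly preperiodic.*
2. *The real polynomials $z^2+c$, $c\neq0$, for which $0$ is periodic and the bounded Fatou components have disjoint closures. (The airplane is one of them.)*
3. *The polynomial $z^2+i$, and the polynomials $z^3+c$ with $c^4+3c^2+3=0$.*

We do not classify the Julia sets which are not well mixed.

Chapter I contains the background and two analytic lemmas. In Chapter II we prove Theorem A. As in [LM] and [BF], the symmetries are made of finitely many branches of the dynamics. The new point is that any horseshoe along an arc produces them. In Chapter III we prove the remaining results. The plan of matching two nested subdivisions with bounded geometry is that of [BM] and [LMM]. We carry it out on the inverse trees of [P], keeping track of the angles.

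# Chapter I. Background.

In Section 1 we recall what we need about Hubbard Trees. In Section 2 we reduce the construction of quasiconformal maps to a problem on the circle.

## 1. Hubbard Trees.

**1.1** Let $f$ be PCF and monic. The following facts can be found in [DH] and [M].

The set $K$ is connected and locally connected. The landing map $\gamma:\mathbf R/\mathbf Z\to J$ of external rays is continuous and onto, and $\gamma(dt)=f(\gamma(t))$. The valence $m(x)$ is finite and equals the number of rays landing at $x$. Consecutive rays at $x$ bound one branch, and $m(x)=\deg_xf\cdot m(f(x))$.

The bounded Fatou components are Jordan domains whose diameters tend to zero. Each has a Riemann map, in which $f$ takes the form $z\mapsto z^\delta$ up to rotation. This defines its *center*, its *radii*, and *internal angles* on its boundary.

A hyperbolic polynomial with connected Julia set has a Julia set quasiconformally equivalent to that of a PCF polynomial [Mc]. So it is enough to prove Theorem A in the PCF case.

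**1.2** Two points of $K$ are joined by a unique *regulated* arc, which meets the closure of each Fatou component in a point or along radii. Let $V$ be a finite forward invariant set containing the critical points, and let $T$ be the union of the regulated arcs joining its points. We always include in $V$ the branch points of $T$. The smallest choice of $V$ gives the *Hubbard Tree*.

Put $V_n=f^{-n}(V)$ and $T_n=f^{-n}(T)$. By [P, I.2.2], $T_n$ is the regulated tree spanned by $V_n$, and its branch points lie in $V_n$. The map $f^n$ sends each edge of $T_n$ homeomorphically onto an edge of $T$.

By [P, I.3.2–3], points of valence at least three are eventually periodic. Also, a periodic point of valence at least two lies on $T$, and all of its branches meet $T$. Hence every point of valence at least three lies in some $V_n$.

**1.3 Realization** ([P, Theorems A and B]). Consider a finite tree with a map $\tau$ of its vertices, local degrees $\delta\ge1$ not all equal to $1$, and rational angles between adjacent edges. A *Julia vertex* is one whose orbit does not reach a cycle containing a vertex with $\delta>1$. Assume that:

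- adjacent vertices have different images;
- $\tau$ multiplies the angles at each vertex $v$ by $\delta(v)$;
- the angles at a periodic Julia vertex with $m$ edges are multiples of $1/m$;
- the ends of every edge between Julia vertices are eventually more than one edge apart.

Then the tree is realized by a PCF polynomial. The valence of a periodic Julia vertex is its number of edges.

## 2. From the Circle to the Plane.

**2.1 Lemma.** *Let $f,g$ be PCF, and let $h:J(f)\to J(g)$ be a homeomorphism. Suppose $h\circ\gamma_f=\gamma_g\circ H$, where $H$ is an orientation preserving quasisymmetric homeomorphism of the circle. Suppose also that on the boundaries of the bounded Fatou components, $h$ preserves orientation and is uniformly quasisymmetric in internal angles. Then $h$ extends to a quasiconformal homeomorphism of $\mathbf C$.*

**Proof.** The boundaries of the bounded components are exactly the Jordan curves in the Julia set, so $h$ matches them bijectively. Extend $h$ to every Fatou component by the Beurling–Ahlfors theorem [BA], with a common bound on the dilatation. Since the diameters of the components tend to zero, the result is a homeomorphism of the sphere.

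The basin of infinity of $f$ is a John domain [CJY]. A homeomorphism of the sphere which is quasiconformal off the boundary of a John domain is quasiconformal ([J], [JS]). $\#$

The next lemma is a form of the usual Markov partition test. Suppose the circle is divided into at least two closed arcs, called *cells*, and that recursively each cell is divided into at least two cells, its *children*. We regard the initial cells as children of the circle.

**2.2 Lemma.** *Let $H$ be a homeomorphism of the circle. Suppose there are $\epsilon,s,C>0$ such that:*

- *(a) $|I'|\ge\epsilon|I|$ and $|HI'|\ge\epsilon|HI|$ whenever $I'$ is a child of $I$;*
- *(b) $|HI'|/|HI|$ is within a factor $C$ of $(|I'|/|I|)^s$ whenever $I'\subset I$ are cells with a common end point.*

*Then $H$ is quasisymmetric, with a constant depending only on $\epsilon,s,C$.*

**Proof.** Fix $\delta\le1/4$. The maximal cells of length at most $\delta$ partition the circle, and have length at least $\epsilon\delta$. Let $I_1,I_2$ be two of them, adjacent at a point $z$. They lie in two distinct children $\hat I_1,\hat I_2$ of the same parent, both with end point $z$. By (a), $|\hat I_1|\asymp|\hat I_2|$ and $|H\hat I_1|\asymp|H\hat I_2|$. By (b), it follows that $|HI_1|\asymp|HI_2|$.

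Now take two adjacent arcs of length $2\delta$. Each contains a cell of this partition, and together they are covered by at most $4/\epsilon+2$ consecutive cells. So their images have comparable lengths. $\#$

# Chapter II. Symmetries.

In Section 1 we find a horseshoe along an arc of $J$, with all the branches hanging from the arc carried along. In Section 2 we turn it into an action of $F$.

## 1. Horseshoes.

**1.1** We choose an oriented open arc $\alpha\subset J$ and a simply connected domain $W\supset\alpha$ which contains no postcritical point. We also choose two subarcs $\alpha_0<\alpha_1$, with disjoint closures contained in $\alpha$, such that some iterate $f^n$ maps each of them homeomorphically onto $\alpha$, preserving orientation.

**Case 1: there is a periodic bounded Fatou component $U$.** Every point of $K-U$ lies on $\partial U$ or in a branch hanging from a unique point of $\partial U$. Only countably many points of $\partial U$ carry such branches.

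Choose $\alpha\subset\partial U$ with ends of valence one, so that neither $\bar\alpha$ nor the branches hanging from it contain a postcritical point. Let $W$ be the domain containing $\alpha$ which is bounded by the radii and external rays at its two ends. The return map of $\partial U$ is conjugate to $t\mapsto Dt$ with $D\geq 2$. So $\alpha_0$ and $\alpha_1$ exist.

**Case 2: there are no bounded Fatou components.** Then the Hubbard Tree $T$ has edges. The part of $J$ over an edge of $T_n$ is the image under $\gamma$ of two intervals of length at most $d^{-n}$. So the number of edges of $T_n$ inside a given edge of $T$ tends to infinity.

Write $e\to e'$ if $e$ contains an edge of some $T_n$, $n\ge1$, which $f^n$ maps onto $e'$. This relation is transitive, so we can choose $e$ such that $e\to e'$ implies $e'\to e$. For large $n$, the edge $e$ contains many edges of $T_n$ with the same image $e'$. Hence, for suitable $n$, it contains as many edges of $T_n$ with image $e$ as we please.

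Select two of these which are disjoint, avoid the ends of $e$, and are mapped with the same orientation. If that orientation is reversed, replace the two inverse branches by their squares. Let $\alpha$ be the interior of $e$. Let $W$ be the component containing $\alpha$ of the complement of the closed rays landing at the ends of $e$.

**1.2** In both cases $f^n$ has univalent inverse branches $\phi_0,\phi_1$ on $W$ with $\phi_i(\alpha)=\alpha_i$. The domain $\phi_i(W)$ is obtained from $\alpha_i$ in the same way as $W$ is obtained from $\alpha$. So $\phi_i(W)$ is a proper subset of $W$. The map $\phi_i$ has a fixed point $p_i\in\alpha_i$, which attracts all of $W$.

The external rays in $W$ fill one interval of angles in Case 1, and two in Case 2, one on each side of $\alpha$. On each interval $\phi_i$ acts as an increasing affine contraction. In Case 1 the same holds for the internal angles of $\alpha$.

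The finite set of rays landing at $p_i$ is invariant under $\phi_i$, so it has just one ray in each interval. Thus no branch hangs from $p_i$, apart from those containing $\alpha$.

## 2. Proof of Theorem A.

For a closed arc $\beta\subset\alpha$, let $P(\beta)$ be the set of points of $J$ which lie on $\beta$ or in a branch hanging from $\beta$. Put
$$S=P([p_0,p_1]),\qquad B=P([\phi_0(p_1),\phi_1(p_0)]).$$
Then $S=\phi_0S\cup B\cup\phi_1S$. Consecutive terms meet in one point, and $S$ meets the closure of $J-S$ only at $p_0$ and $p_1$.

For a binary word $w=w_1\dots w_k$, write $\phi_w=\phi_{w_1}\circ\dots\circ\phi_{w_k}$. Consider a finite binary tree with leaves $w^1,\dots,w^r$ and interior vertices $u^1,\dots,u^{r-1}$, both listed from left to right. It decomposes $S$ into a chain
$$\phi_{w^1}S,\quad\phi_{u^1}B,\quad\phi_{w^2}S,\quad\dots,\quad\phi_{u^{r-1}}B,\quad\phi_{w^r}S.$$

An element of $F$ is given by two such trees with the same number of leaves [CFP]. Map each term of the first chain to the corresponding term of the second by the appropriate $\phi_{v'}\circ\phi_v^{-1}$, and use the identity off $S$. This defines a homeomorphism $h$ of $J$.

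Splitting the $j$-th leaf of both trees does not change $h$. So we obtain a homomorphism from $F$. It is injective, because different words $w$ give different sets $\phi_wS$.

On external angles, $h$ is induced by a piecewise affine homeomorphism with finitely many pieces. In Case 1 it is also piecewise affine in the internal angles of $\partial U$. On the boundary of any other bounded component it is a rotation in internal angles. By Lemma I.2.1, $h\in QC(J)$. $\#$

# Chapter III. Well Mixed Trees.

In Sections 1 and 2 we cut a well mixed Julia set into pieces whose size is controlled by the inverse trees. In Section 3 we show that two such pieces can be subdivided in the same pattern, without losing this control. Theorem B follows in Section 4. In Section 5 we construct the examples.

## 1. Levels.

**1.1** Let $f$ be well mixed. By (W1), a point on the boundary of a bounded Fatou component has valence at most two. It is not critical, since several components would meet there. It is not postcritical either, since its critical preimage would lie on such a boundary.

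Let $Y$ be the finite invariant set of points at which the Hubbard Tree leaves the components whose centers are vertices. Add to the vertices all points of $f^{-k}(Y)$ on the boundaries of these components, taking $k$ so large that each boundary receives at least two. This adds only radii to the tree. From now on $V$ and $T$ denote the enlarged vertex set and tree.

The *level* of a node is the least $n$ for which the point, or the center, belongs to $V_n$. Every node has a level. Pulling back from $n=0$, we get:

**(L1)** A Fatou node $\bar U$ of level greater than $n$ is disjoint from $V_n$. If its level is at most $n$, then $T_n\cap\bar U$ consists of at least two radii. Their end points are the points of $V_n\cap\partial U$, and have valence two.

The edges of $T_n$ other than these radii are called *free*. Near a node passed by a free edge, $f^n$ is a local homeomorphism. So (W2) gives:

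**(L2)** The set of types passed by an oriented free edge of any $T_n$ is $\Theta$.

Let $A_n=\gamma^{-1}(V_n)$. This is the preimage of the finite set $A_0$ under multiplication by $d^n$. So there is $c>0$ such that:

**(L3)** Consecutive angles of $A_n$ are at distance between $cd^{-n}$ and $d^{-n}$.

**1.2** Fix $p$ such that $2^{-p}<c$, and such that each oriented free edge of $T$ passes through nodes of every type in $\Theta$ with level at most $p$. A free edge of $T_n$ then passes through such nodes with level at most $n+p$.

The *part of $J$ over* an arc consists of the points of $J$ in the closure of the component of $K$, minus the ends of the arc, which contains its interior. For a free edge of $T_n$, this part contains no point of $V_n$ except the two ends. Its rays therefore fill two intervals of length at most $d^{-n}$.

## 2. Pieces.

**2.1 Definition.** A regulated arc is *legal* if all the nodes it passes through have types in $\Theta$. A *piece* is a subset of $J$ of one of three kinds.

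- A *strip* is the part of $J$ over an oriented legal arc which joins two different nodes and meets them only at its ends. The arc is its *spine*.
- A *sector* is a closed counterclockwise arc of some $\partial U$, with two distinct ends of valence two, together with the branches hanging from its interior points. The arc is its *spine*.
- A *limb* is the closure of a branch at a point $x$ of a node, where the branch does not meet that node. Its only *end* is $x$.

The rays landing on a piece, away from its ends, fill two intervals for a strip and one interval otherwise. Their closures are the *cells* of the piece.

We will fix a constant $M$ in 3.1. A piece has *rank* $n$ if its ends lie in $V_n$ and its cells have length at most $Md^{-n}$. By (L3), the cells of a piece with ends in $V_n$ have length at least $cd^{-n}$. A piece may have several ranks.

**2.2 Definition.** The *marks* of a strip are the nodes its spine passes through. The *marks* of a sector are the interior points of its spine which lie in some $V_n$. Such a point has the least such $n$ as its level, and all these points are given one and the same type.

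Each mark has *side pieces*:

- a point node of type $(m,k)$ has $k-1$ limbs on one side of the spine and $m-k-1$ on the other;
- a Fatou node has one sector on each side;
- a mark of a sector has one limb.

Removing finitely many marks from the spine leaves arcs, called *gaps*. The piece is then the union of the side pieces of these marks and of pieces of its own kind over the gaps. The *$n$-gaps* are the gaps left by all marks of level at most $n$.

**2.3 Lemma.** *Consider a strip or sector with ends in $V_i$.*

- *(a) If $n\ge i$, every $n$-gap contains marks of level at most $n+\ell p$ with any $\ell$ prescribed types (in $\Theta$, for a strip), in any prescribed order.*
- *(b) If $n\ge i+p$, the piece over an $n$-gap has cells of length at most $2d^{p-n}$.*
- *(c) The side pieces of a mark of level $j>i$ have ends in $V_j$ and cells of length at most $d^{1-j}$.*

**Proof.** Take first a strip. Its spine lies in $T_i$.

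An $n$-gap contains a free edge of $T_n$. This edge passes through a mark of the first prescribed type, with level at most $n+p$. The rest of the gap contains a free edge of $T_{n+p}$, and we repeat. This proves (a).

By 1.2, an $n$-gap cannot contain a whole free edge of $T_{n-p}$. So it lies in one such edge, or in two which meet at a point of valence two. This proves (b).

A mark of level $j>i$ is passed by a free edge of $T_{j-1}$ contained in the spine. Its side pieces lie in the part of $J$ over that edge, and by (L1) their ends lie in $V_j$. This proves (c).

For a sector, an $n$-gap joins consecutive points of $V_n\cap\partial U$. By (L1), the branches hanging from it contain no point of $V_n$. So its cell has length at most $d^{-n}$, which gives (b) and (c). The cell has length at least $cd^{-n}>d^{-n-p}$, so it contains an angle of $A_{n+p}$ in its interior. By (L1) the gap then contains a mark of level at most $n+p$. Repeating gives (a). $\#$

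## 3. Common Subdivisions.

**3.1** Let $f,g$ be well mixed, with the same set $\Theta$. Primes refer to $g$. Take $c$ and $p$ valid for both maps, fix $\theta_0\in\Theta$, and put
$$D=\max(d,d'),\qquad C=2D^{p+1}/c,\qquad\ell=\lfloor C\rfloor+1.$$
The constant $M$ may be any number with $M\ge2D^{(\ell+1)p}$.

In the next lemma it is essential that $M$ does not depend on $L$.

**3.2 Lemma.** *Let $P,P'$ be two strips or two sectors, with ends in $V_i$ and $V'_{i'}$, and with cells of length at most $Ld^{-i}$ and $Ld'^{-i'}$. There are finite sequences of marks on $P$ and $P'$, with the same types in the same order, such that:*

- *(a) the marks have levels at most $i+N$ and $i'+N$, and the pieces over the gaps have ranks in $[i,i+N]$ and $[i',i'+N]$, where $N$ depends only on $L$, $f$ and $g$;*
- *(b) the first and last of these pieces have rank $i+2p$ in $P$, and rank $i'+2p$ in $P'$.*

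**Proof.** By Lemma 2.3(a), $P$ has at least two $(i+p)$-gaps. In the first and in the last, choose a mark of level at most $i+2p$, and of type $\theta_0$ if $P$ is a strip. By Lemma 2.3(b), the two outer pieces have cells of length at most $2d^{-i}$. So they have rank $i+2p$. Do the same in $P'$. It remains to subdivide the two middle pieces.

For $n\ge i+3p$, let $r(n)$ be the number of $n$-gaps of the middle piece of $P$. Lemma 2.3 and (L3) give
$$r(i+3p)\le LD^{3p}/c,\qquad r(n+1)\le Cr(n),\qquad r(n+p)\ge2r(n).$$
The same holds for $r'$. Start with $n=i+3p$ and $n'=i'+3p$. Increase the index on the side with fewer gaps, until it first has at least as many as the other. The numbers $r=r(n)$ and $r'=r'(n')$ now have ratio between $1/C$ and $C$. The number of steps is bounded in terms of $L$.

We now merge the $r-1$ marks of level at most $n$ with the $r'-1$ marks of level at most $n'$. Place the former at the points $a/r$ of $(0,1)$, and the latter at the points $b/r'+\eta$, where $\eta>0$ is small and irrational. Read off the types from left to right. Each interval left by one family contains at most $\ell$ members of the other.

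By Lemma 2.3(a), we can insert the missing types in the $n$-gaps of $P$, using marks of level at most $n+\ell p$. We do likewise in $P'$. The two sequences of types now agree.

Each resulting piece in the middle of $P$ has ends in $V_{n+\ell p}$ and lies over an $n$-gap. Its cells have length at most $2d^{p-n}\le Md^{-(n+\ell p)}$. So it has rank $n+\ell p$. The same holds in $P'$. $\#$

**3.3 Definition.** A *matched pair* consists of a piece for $f$ and a piece of the same kind for $g$, each with a chosen rank.

**3.4 Proposition.** *There is $N$ with the following property. Every matched pair, of ranks $(n,n')$, can be divided into finitely many matched pairs so that:*

- *(a) each cell is divided into at least two cells, and cells and ends correspond in the same order on the two sides;*
- *(b) the new ranks lie in $[n,n+N]$ and $[n',n'+N]$;*
- *(c) a new pair which contains an end of the old pair has ranks $(n+t,n'+t)$ for some $t$;*
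- *(d) the two sectors created at a Fatou node receive the same rank.*

**Proof.** For strips and sectors, apply Lemma 3.2 with $i=n$, $i'=n'$ and $L=M$. Corresponding marks have the same type, so their side pieces correspond. The side pieces of a mark of level $j>n$ have rank $j$, by Lemma 2.3(c). Those of a mark of level at most $n$ have ends in $V_n$ and lie in the old piece, so they have rank $n$.

Now let $P$ be a limb of rank $n$, with end $x$. Walk from $x$ into $P$ along $T_n$, never turning back, by these rules:

- at a vertex of valence two, go on;
- at a point node, choose a branch which gives a type in $\Theta$, as (W3) allows;
- at a Fatou center, leave by another radius, as (L1) allows.

The walk is legal, by (L2) and (W3). It stops in one of two ways.

In the first, the branch to be entered contains no point of $V_n$. Let $Q$ be the closure of that branch. Its cell has length between $cd^{-n}$ and $d^{-n}$, so it contains an angle of $A_{n+p}$ in its interior. Hence $Q$ begins with an edge $e$ of $T_{n+p}$, which is free by (L1). We continue the walk along $e$.

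In the second, we reach a point of valence one. Let $e$ be the last edge, which is free, and let $Q$ be the part of $J$ over it.

In both cases $e$ passes through a node $\nu$ of type $\theta_0$ and level at most $i=n+2p$. End the walk where it first meets $\nu$. Then $P$ is the union of the strip $S$ over the walk, the side pieces of $\nu$, and the limb beyond $\nu$. All of these except $S$ lie in $Q$. They have ends in $V_i$ and cells of length at most $2d^{-n}$, so they have rank $i$.

Do the same in $P'$, and apply Lemma 3.2 to $S$ and $S'$, with $i=n+2p$, $i'=n'+2p$ and $L=MD^{2p}$. It remains to give ranks to the side pieces of a chosen mark, say of level $j$.

- If $j\le n$, they have ends in $V_n$ and lie in $P$. So they have rank $n$.
- If $n<j\le i$, they lie in $Q$, or in the part of $J$ over a free edge of $T_n$ traversed by the walk. So they have rank $i$.
- If $j>i$, they have rank $j$, by Lemma 2.3(c).

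Finally, the new pair containing $x$ has ranks $(n+4p,n'+4p)$. $\#$

## 4. Proof of Theorem B.

Clearly (1) implies (2).

**4.1 (2) implies (3).** An arc joining two nodes lies in some $T_n$. By (L2), it passes through only finitely many nodes with types outside $\Theta$. By Lemma 2.3(a), every type in $\Theta$ occurs infinitely often along any spine of a strip. Thus $\Theta$ is the set of types which occur infinitely often between some two nodes.

The nodes passed between two given nodes are those which separate them in $K$. Their types depend only on the cyclic order of the branches. So an orientation preserving homeomorphism of the plane preserves $\Theta$. One which reverses orientation replaces $(m,k)$ by $(m,m-k)$. This also preserves $\Theta$, by (W2) applied to both orientations of an edge.

**4.2 (3) implies (1).** In each Julia set choose a node of type $\theta_0$ on a free edge of $T$. Cut the Julia set into the side pieces of this node and the two remaining limbs. For $M$ large enough these form matched pairs. Apply Proposition 3.4 repeatedly.

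A cell of rank $n$ has length between $cd^{-n}$ and $Md^{-n}$. By 3.4(b), each child is longer than a fixed fraction of its parent, on both sides. As there are at least two children, the lengths tend to zero uniformly. So there is an orientation preserving homeomorphism $H$ of the circle which takes each cell to its partner.

Let $I'\subset I$ be cells with a common end point. By 3.4(c), the rank increases from $I$ to $I'$ by the same amount $t$ on both sides. Hence
$$|I'|/|I|\asymp d^{-t},\qquad|HI'|/|HI|\asymp d'^{-t},$$
with uniform constants. Lemma I.2.2 applies with $s=\log d'/\log d$, and $H$ is quasisymmetric.

The diameters of the pieces tend to zero, since $\gamma_f$ and $\gamma_g$ are uniformly continuous. Two pieces of the same generation can meet only at their ends, and they meet exactly when their partners do. It follows that $\gamma_f(t_1)=\gamma_f(t_2)$ if and only if $\gamma_g(Ht_1)=\gamma_g(Ht_2)$. Thus $H$ induces a homeomorphism $h:J(f)\to J(g)$, which takes each piece to its partner.

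Let $U$ be a bounded Fatou component of $f$. Its boundary stays inside one piece until it is divided into sectors. This must happen, because the pieces shrink. From then on, the spines of the sectors form nested partitions of $\partial U$, which $h$ carries in order to those of some $\partial U'$.

Let $D_n(U)$ be the degree of $f^n$ on $U$. The spine of a sector of rank $n$ consists of at most $M/c$ arcs between consecutive points of $V_n$. The map $f^n$ sends each of these homeomorphically onto one of finitely many arcs. So the internal length of the spine is comparable to $1/D_n(U)$.

With 3.4(b) and 3.4(d), this gives condition (a) of Lemma I.2.2 on $\partial U$, uniformly in $U$. Moreover $f^n(U)$ is one of the finitely many components with center in $V$. Therefore
$$D_{n+t}(U)/D_n(U)\asymp e^{\chi t},$$
where $\chi>0$ depends only on the cycle into which $U$ falls. The same holds for $U'$, with some $\chi'$. So 3.4(c) gives condition (b), with $s=\chi'/\chi$ in a finite set.

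Hence $h$ is uniformly quasisymmetric in internal angles. By Lemma I.2.1 it extends to a quasiconformal homeomorphism of $\mathbf C$.

**4.3 Approximation.** Let $h_0$ be an orientation preserving homeomorphism of $\mathbf C$ with $h_0(J(f))=J(g)$. For large $n$, cut $J(f)$ at all point nodes of level at most $n$, and at all points of $V_n$ on the boundaries of Fatou components. Since the branch points of $T_n$ lie in such nodes, this yields finitely many strips, sectors and limbs. The strips are legal by (L2).

The rays landing at the cut points become dense as $n\to\infty$. So these pieces, and their images under $h_0$, are uniformly small.

The images are pieces of the same kinds, because $h_0$ preserves nodes and types. Their ends lie in some $V'_{n'}$. For point nodes this is I.1.2. For a point of valence two on a Fatou boundary it follows from (L1), since the branch hanging there meets $V'_{n'}$ for large $n'$.

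So for large $M$ we have matched pairs, and we can start 4.2 from them. The resulting quasiconformal map sends each of these pieces onto the same set as $h_0$ does. It is therefore uniformly close to $h_0$ on $J(f)$. $\#$

## 5. Examples.

**5.1 Proof of Theorem C.** Only finitely many valences occur in a PCF Julia set, so $\Theta(f)$ is finite. We saw in 4.1 that it is symmetric.

Conversely, let $\Theta$ be given. List its point types as $(m_j,k_j)$, $1\le j\le r$, adding copies of $(2,1)$ so that $r\ge3$. Take an interval $T$ with consecutive vertices $v_0,\dots,v_{r+1}$. Put $\tau(v_j)=v_0$ for even $j$, and $\tau(v_j)=v_{r+1}$ for odd $j$. Give $v_j$, for $1\le j\le r$, local degree $m_j$ and angle $k_j/m_j$. The two ends have degree one.

If $\circ\in\Theta$, insert a fixed vertex $u$ between $v_2$ and $v_3$, with degree three and angle $1/2$.

Every edge between Julia vertices maps onto all of $T$, and the other conditions of I.1.3 are immediate. So $T$ is the Hubbard Tree of a PCF polynomial. The ends of $T$ have valence one, and $v_j$ has valence $m_j$. There are no periodic point nodes. So the point nodes are the iterated preimages of the $v_j$ with $m_j\ge3$.

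Every edge, including those at $u$, has a subarc which an iterate maps homeomorphically onto $T$. An interior point of an edge keeps its type until it first lands on a vertex. This proves (W2) and (W3).

Condition (W1) needs proof only when $u$ is present. Let $U$ be its Fatou component. The ends of $T$ are not on $\partial U$, since the arcs from $u$ to them cross the Julia points $v_2$ and $v_3$. So no iterated preimage of a $v_j$ lies on the boundary of a bounded Fatou component.

In particular no point node does, and every iterate is a local homeomorphism at each point of such a boundary. If two components touched, their images would remain distinct forever. This is impossible, since both eventually map to $U$. $\#$

**5.2 Proof of Corollary D.** In (1) and (2) the Hubbard Tree is a real interval. So all periodic points of $J$ have valence at most two.

Every edge contains an iterated preimage of $0$ in its interior. Otherwise it would contain a nondegenerate interval of $J$ on which all iterates are monotone. This is impossible, because $f$ is expanding on $J$ for a metric in which $T\cap J$ has finite length [M].

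In (2), it follows that $f$ is well mixed with $\Theta=\{\circ\}$.

In (1), the postcritical points lie in the interior of the interval $K\cap\mathbf R$, so they have valence two. The nodes are thus the iterated preimages of $0$, and have valence four. The symmetry $z\mapsto-z$ shows that the two real branches at $0$ are opposite. So $f$ is well mixed with $\Theta=\{(4,2)\}$.

For $z^2+i$, the tree is a tripod with a fixed center $\alpha$ and ends $i$, $i-1$, $-i$. The point $0$ lies on the last arm. The ends have valence one, so the nodes are the iterated preimages of $\alpha$, and have valence three. The edges map as follows:
$$[\alpha,0]\to[\alpha,i]\to[\alpha,i-1]\to[\alpha,0]\cup[0,-i],\qquad[0,-i]\to[i,\alpha]\cup[\alpha,i-1].$$
So every edge eventually covers $[0,-i]$ in both directions, and $[0,-i]$ passes through a preimage of $\alpha$. Hence $z^2+i$ is well mixed with $\Theta=\{(3,1),(3,2)\}$.

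The cubic polynomials in (3) are those of [P, II.2.11]. Their tree is the interval of 5.1 with $r=1$ and $m_1=3$. The second iterate maps each edge over the whole tree in both directions. So they are well mixed with the same set $\Theta$.

Theorem B now applies to each list. $\#$
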